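\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\gA}{\mathfrak{A}}
\newcommand{\gS}{\mathfrak{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\comps}{\mathbb{C}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Ad}{\operatorname{Ad}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}

\begin{document}

\title{The absence of particles with infinite statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  We prove that, in a four-dimensional local quantum field theory with
  the Bisognano--Wichmann property, no particle carrying a localizable
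  charge obeys infinite statistics. The particle may be massless, or
  its mass may be embedded in the continuum. For sectors without
  particles we give a necessary and sufficient condition for finite
  statistics.
\end{abstract}
\maketitle

This paper asks whether a particle of a local relativistic theory can
obey infinite statistics. The answer is known to be negative when the
mass shell of the particle is isolated \cite{Fre81,BF}, a condition
that fails in the presence of massless particles. Our main result
gives the same answer without this condition (Theorem~1). We deduce it
from a criterion for finite statistics which applies to every
covariant sector (Theorem~2).

One speaks of infinite statistics when all irreducible representations
of the permutation groups $\gS_n$ occur among the many-particle states.
Greenberg's model \cite{Greenberg} and its deformations
\[
  a(k)a^\dagger(\ell)-q\,a^\dagger(\ell)a(k)=\delta_{k,\ell},\qquad -1<q<1,
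\]
realize it on a Hilbert space, as Zagier showed \cite{Zagier}, and
Stanciu constructed their energy operator \cite{Stanciu}. The fields of
these models are not local. Within local theory, infinite statistics is
the case left open by the classification of Doplicher, Haag and Roberts
\cite{DHR1,DHR2}. It does occur for nets on the circle
\cite{Fre94,Carpi}. Whether it can be excluded in four dimensions is
recorded as an open problem in \cite{Carpi}, and its absence is a
hypothesis in \cite{CDR}.

We now fix the setting. Let $O\mapsto\cA(O)$ be a net of von Neumann
algebras on a separable Hilbert space $\cH$, indexed by the double
cones of $\reals^4$. For an open set $S$, let $\cA(S)$ be the von
Neumann algebra generated by the $\cA(O)$ with $O\subset S$, and let
$S'$ be the interior of the spacelike complement of $S$. The quasi-local
$C^*$-algebra is $\gA$. We assume the following.
\begin{enumerate}
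\item[(A1)] The net is covariant under a positive energy representation
  $U$ of $G=\reals^4\rtimes SL(2,\comps)$. The vacuum $\Omega$ is the
  only translation invariant unit vector up to a phase, and it is cyclic
  for every $\cA(O)$.
\item[(A2)] Haag duality holds: $\cA(O)=\cA(O')'$.
\item[(A3)] The Bisognano--Wichmann property holds \cite{BW,GL95}. Let
  $W$ be a wedge, $\Lambda_t$ its future directed boosts,
  $U(\Lambda_t)=e^{itK}$, and $j$ the reflection in its edge. Then the
  modular objects of $(\cA(W),\Omega)$ satisfy
  \[
    \Delta^{1/2}=e^{-\pi K},\qquad J\cA(O)J=\cA(jO),\qquad JU(g)J=U(jgj).
  \]
\end{enumerate}
We write $\alpha_g=\Ad U(g)$ and $\omega=\langle\Omega,\cdot\,\Omega\rangle$.
Wedge algebras are factors, and $\cA(W)'=\cA(W')$.

A \emph{sector} is an irreducible representation of $\gA$ which, for
every double cone $O$, is equivalent to the vacuum representation on the
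observables in $O'$. By (A2) it can be realized as an endomorphism $\rho$
of $\gA$ acting trivially on these observables, for any chosen $O$. We
call $\rho$ \emph{covariant} if there is a positive energy representation
$U_\rho$ of $G$ such that $\beta_g=\Ad U_\rho(g)$ satisfies
$\beta_g\circ\rho=\rho\circ\alpha_g$. It \emph{contains a particle} if
the mass operator of $U_\rho$ has an eigenvalue $m\ge0$.

The statistics of $\rho$ is given by unitary representations
$\varepsilon_n$ of $\gS_n$ with values in $\cA(O)\cap\rho^n(\gA)'$. By
\cite{DHR1} there are two possibilities. Either the Young diagrams that
occur have a bounded number of rows or of columns; this is \emph{finite
statistics}, which comprises the Bose and Fermi cases and parastatistics.
Or all diagrams occur; this is \emph{infinite statistics}, and then the
$n!$ operators $\varepsilon_n(s)$, $s\in\gS_n$, are linearly independent.

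Finally, put $x_\perp=(x_1,x_2)$ and let
\[
  \cD=\{x\in\reals^4 : x_0>|x_\perp|\}
\]
be the future of the $x_3$-axis. It is invariant under the group
$\Gamma\cong SL(2,\reals)$ of Lorentz transformations that fix this axis
pointwise. Let $\cC$ be the commutant of the algebras $\rho(\cA(O))$,
$O\subset\cD$.

\begin{thm}
  A covariant sector which contains a particle has finite statistics.
\end{thm}

\begin{thm}
  For a covariant sector $\rho$ the following are equivalent.
  \begin{enumerate}
  \item[(i)] $\rho$ has finite statistics.
  \item[(ii)] $\rho$ is irreducible on the observables in $\cD$, that is,
    $\cC=\comps 1$.
  \item[(iii)] Some normal state $\psi$ on $B(\cH)$ satisfies
    $\psi\circ\beta_\gamma=\psi$ on $\cC$ for all $\gamma\in\Gamma$.
  \end{enumerate}
\end{thm}

\begin{rmk}
  Theorem~1 assumes nothing about the spectrum near the mass shell. It
  covers massless particles and massive particles accompanied by
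  massless ones. On the other hand, \cite{Fre81,BF} need neither Lorentz
  covariance nor (A3), and \cite{BF} also treats charges localized in
  spacelike cones.
\end{rmk}

\begin{rmk}
  Condition (ii) is weak. Every straight causal line ends up in $\cD$,
  except possibly for light rays perpendicular to the $x_3$-axis. The
  condition holds in all sectors if $\cA(\cD\cap O')=\cA(O')$ for
  $O\subset\cD$. Indeed, $\cC$ then commutes with $\rho(\cA(O_2))$
  whenever $O_2$ is spacelike to some $O\subset\cD$, and every $O_2$ is.
  We have not proved that (ii) follows from (A1)--(A3) alone. For sectors
  with purely continuous mass spectrum the problem is thus reduced to
  (ii), but not settled.
\end{rmk}

\begin{rmk}
  The proof compares two unitary representations of the non-amenable
  group $\Gamma$. One comes from a $\Gamma$-invariant region and has
  almost invariant vectors. The other comes from a wedge and has a
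  spectral gap unless the statistics is finite. Several ingredients are
  borrowed. The conjugate of $\rho$ is that of Guido and Longo
  \cite{GL92}. Proposition~3 is a form of the invariance of the weight
  studied in \cite{Longo,BCL}, and Proposition~4 reads Longo's dimension
  formula \cite{Longo} backwards. The detectors in Proposition~1 are
  those of Araki and Haag \cite{AH}. The idea of playing a non-amenable
  group against a commuting one is familiar from \cite{Popa}.
\end{rmk}

The proofs occupy five propositions. We use modular theory as in
\cite{Takesaki}, and two elementary facts.
\begin{enumerate}
\item[(F1)] If the von Neumann algebras $N_c$ decrease to $N_\infty$ as
  $c\to\infty$, then $\|\chi|_{N_c}\|\to\|\chi|_{N_\infty}\|$ for every
  normal functional $\chi$. This follows from weak compactness of the
  unit ball.
\item[(F2)] In a unitary representation of $G$, a vector annihilated by
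  one component of the momentum is translation invariant. This follows
  from the Lorentz quasi-invariance of the spectral measure and Fubini's
  theorem.
\end{enumerate}
From now on $\rho$ is a covariant sector, and $e_0,\dots,e_3$ are the
coordinate unit vectors.

\begin{prop}
  If $\rho$ contains a particle, then condition {\rm(iii)} holds.
\end{prop}

\begin{proof}
  Let $P_0,\bP$ be the energy and momentum of $U_\rho$. It suffices to
  find a nonzero $U_\rho$-invariant subspace whose vector states $\psi$
  satisfy
  \begin{equation}\label{eq:STAT}
    \psi(\beta_{te_0}(B))=\psi(B),\qquad B\in\cC,\ t\in\reals.
  \end{equation}
  Indeed, the algebras $\beta_{-te_0}(\cC)$ decrease to
  $\rho(\gA)'=\comps1$ as $t\to\infty$. By (F1) and \eqref{eq:STAT}, all
  these states then agree on $\cC$. In particular $\psi$ and
  $\psi\circ\beta_\gamma$ do.

  If $U_\rho$ has translation invariant vectors, they form such a
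  subspace. Suppose it has none. Let $\cH_m$ be the eigenspace of mass
  $m$, with projection $E_m$, and put $\epsilon(\bp)=(\bp^2+m^2)^{1/2}$.
  We show that $B_m=E_mBE_m$ commutes with $P_0$ for every $B\in\cC$,
  which gives \eqref{eq:STAT}.

  For $\lambda>0$ let $\mathcal L_\lambda$ consist of the operators
  $L=\int f(x)\beta_x(\rho(A))\,d^4x$, where $A$ is local and $f$ is a
  Schwartz function whose Fourier transform $\int f(x)e^{ikx}d^4x$ has
  compact support in $\{k_0<-\lambda\}$. Such an $L$ is almost local and
  lowers the energy by more than $\lambda$. By Buchholz's lemma
  \cite[Lemma~2.2]{Buchholz}, the operators
  \[
    Q_t(X)=\int_X\beta_{(t,\bx)}(L^*L)\,d^3x,\qquad X\subset\reals^3,
  \]
  are bounded on each subspace of bounded energy, uniformly in $X$ and
  $t$. They change the energy by a bounded amount. Put
  $Q_t=Q_t(\reals^3)$; this operator commutes with $\bP$.

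  Let $\cH_m^0$ consist of the vectors in $\cH_m$ whose momentum support
  is compact and disjoint from $\{p_3=0\}$. It is dense by (F2). For
  $\Psi\in\cH_m^0$ the $\cH$-valued function
  $u_t(\bx)=LU_\rho(-t,-\bx)\Psi$ is square integrable. It is obtained
  from $u_0$ by the Fourier multiplier $\chi(\bp)e^{-it\epsilon(\bp)}$,
  with $\chi\in C_c^\infty(\{p_3\neq0\})$. On the support of $\chi$ the
  velocity $v=\bp/\epsilon(\bp)$ satisfies $|v_\perp|\le1-2\delta$ for
  some $\delta>0$. Put
  \[
    X_t=\{\bx:|x_\perp|\le(1-\delta)t,\ |x_3|\le2t\}.
  \]
  By non-stationary phase, the $L^2$-norm of $u_t$ outside $X_t$ tends to
  zero as $t\to\infty$. (This is clear for compactly supported initial
  data, and extends by density.) Thus
  $\langle\Psi,Q_t(X_t^c)\Psi\rangle\to0$. By positivity and the uniform
  bound, $Q_t(X_t^c)\Psi\to0$.

  For $\bx\in X_t$, the double cone of radius $\delta t/2$ around
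  $(t,\bx)$ lies in $\cD$. Almost locality therefore gives
  $\|[B,Q_t(X_t)]\|\to0$. Hence, for $\Phi,\Psi\in\cH_m^0$,
  \[
    \langle\Phi,BQ_t\Psi\rangle-\langle Q_t\Phi,B\Psi\rangle\longrightarrow0 .
  \]
  Now $Q_t\Psi=e^{it(P_0-\epsilon(\bP))}Q_0\Psi$, whose time average
  tends to $E_mQ_0\Psi$ by the mean ergodic theorem. So $B_m$ commutes
  with $E_mQ_0E_m$, which is essentially self-adjoint on $\cH_m^0$.
  Consequently $B_m$ and $B_m^*$ preserve the common kernel
  $\mathcal K_\lambda\subset\cH_m$ of these operators,
  $L\in\mathcal L_\lambda$.

  The space $\mathcal K_\lambda$ reduces $P_0$, and its vectors of bounded
  energy are those annihilated by all $L\in\mathcal L_\lambda$. Let $e$
  be the infimum of the spectrum of $P_0$. Vectors in $\cH_m$ of energy
  at most $e+\lambda$ belong to $\mathcal K_\lambda$. Conversely, let
  $\Psi\in\mathcal K_\lambda$ have bounded energy, at least
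  $e+\lambda+2\delta$ for some $\delta>0$, and let $\Phi\ne0$ have energy
  at most $e+\delta$. For each local $A$ there is $L\in\mathcal L_\lambda$
  with $\langle\Phi,\rho(A)\Psi\rangle=\langle\Phi,L\Psi\rangle=0$, so
  $\Psi=0$ by irreducibility. Thus $\mathcal K_\lambda$ is the spectral
  subspace $\{P_0\le e+\lambda\}$ of $\cH_m$. Since $\lambda>0$ is
  arbitrary, $B_m$ commutes with $P_0$.
\end{proof}

We turn to the first representation of $\Gamma$. For $x\in\cD$ put
$\tau(x)=(x_0^2-|x_\perp|^2)^{1/2}$, and define
\[
  \cR=\{x\in\cD:x_3>\tau(x)\},\qquad W=\{x:x_1+1>|x_0-2|\}.
\]
The region $\cR$ is $\Gamma$-invariant, and $\cR+ce_3\subset\cR$ for
$c\ge0$. For $x,y\in\cD$ the reversed Cauchy--Schwarz inequality gives
\[
  (x_0-y_0)^2-|x_\perp-y_\perp|^2\le(\tau(x)-\tau(y))^2 .
\]
Hence $y\in\cD$ is spacelike to $\cR$ if $y_3<-\tau(y)$. In particular
$\Omega$ is cyclic and separating for $N=\cA(\cR)$. Let $J_N$ be its
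modular conjugation.

Let $O\subset O_1$ be the double cones of radii $1/10$ and $1/2$ centred
at $(2,0,0,4)$. Both lie in $\cR\cap W$. We take $\rho$ localized in $O$,
and put
\[
  z(g)=U_\rho(g)U(g)^*,\qquad
  g\cdot B=U_\rho(g)BU(g)^*=z(g)\alpha_g(B).
\]
The second formula is an isometric action of $G$ on $B(\cH)$, and
$(g\cdot B')(g\cdot B)^*=\beta_g(B'B^*)$. By (A2), $z(g)$ belongs to the
algebra of any double cone containing $O\cup gO$. So $z(g)\in N$ for $g$
near the identity. The identity $z(gh)=z(g)\alpha_g(z(h))$ extends this
to all $g\in\Gamma$, and to $g=ce_3$ with $c\ge0$. It follows that
$\beta_\gamma$ is an automorphism of $N$ for $\gamma\in\Gamma$, with
canonical implementation
\[
  T(\gamma)=z(\gamma)\,J_Nz(\gamma)J_N\,U(\gamma).
\]

\begin{prop}
  If condition {\rm(iii)} holds, there are unit vectors $\xi_c$ such that
  $\|T(\gamma)\xi_c-\xi_c\|\to0$ as $c\to\infty$, for every
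  $\gamma\in\Gamma$.
\end{prop}

\begin{proof}
  The algebras $N_c=\beta_{ce_3}(N)$ decrease. Let $A\in\cA(O_2)$ with
  $O_2\subset\cD$. For large $c$ the double cone $O_2-ce_3$ is spacelike
  to $\cR\supset O$, so
  $\beta_{-ce_3}(\rho(A))=\alpha_{-ce_3}(A)\in N'$. Therefore
  $\bigcap_cN_c\subset\cC$.

  Let $\psi$ be as in (iii) and put $\psi_c=\psi\circ\beta_{ce_3}|_N$.
  Since $\Gamma$ commutes with the translations along $e_3$, (F1) gives
  \[
    \|\psi_c\circ\beta_\gamma-\psi_c\|
    =\|(\psi\circ\beta_\gamma-\psi)|_{N_c}\|\longrightarrow0 .
  \]
  Take for $\xi_c$ the vector representing $\psi_c$ in the natural cone
  of $N$, and apply the Powers--St{\o}rmer inequality.
\end{proof}

The second representation is built from the wedge $W$. Put $M=\cA(W)$,
let $J,j,\Lambda_t,K$ be as in (A3), and write
$U_\rho(\Lambda_t)=e^{itK_\rho}$. The endomorphism $\rho$ extends normally
to $M$. The conjugate $\bar\rho(A)=J\rho(JAJ)J$ is localized in
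$jO\subset W'$, and it is covariant under
$U_{\bar\rho}(g)=JU_\rho(jgj)J$. The product $\sigma=\bar\rho\rho$ is
covariant under the representation
$U_\sigma(g)=\bar\rho(z(g))U_{\bar\rho}(g)$, and
\begin{equation}\label{eq:SIGMA}
  U_\sigma(g)\bar\rho(B)=\bar\rho(g\cdot B)\,U_{\bar\rho}(g),\qquad B\in\gA .
\end{equation}

Let $\cS$ be the semigroup of elements $g=x\Lambda_t$, where $t\in\reals$
and $x=(x_0,x_1,0,0)$ is a translation with $x_1\ge|x_0|$. It maps $W$
into itself. Since $\bar\rho$ acts trivially on the local algebras in $W$,
we have $g\cdot M\subset M$ and
\begin{equation}\label{eq:SEMI}
  U_\sigma(g)B=(g\cdot B)\,U_{\bar\rho}(g),\qquad
  U_\sigma(g)BU_\sigma(g)^*=\beta_g(B)\qquad(g\in\cS,\ B\in M).
\end{equation}
Let $a_t\in\Gamma$ be the boost which multiplies $x_0\pm x_1$ by
$e^{\pm t}$. The edge of $W$ passes through $y=(2,-1,0,0)$, so
$a_t=(a_ty-y)\Lambda_t$. The translation $x=a_ty-y$ has $x_0+x_1=e^t-1$
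and $x_0-x_1=3(e^{-t}-1)$. Thus
\begin{equation}\label{eq:COMPRESS}
  a_t\in\cS\qquad\text{for } t\ge0 .
\end{equation}

We call $B\in M$ \emph{analytic} if $B(t)=\Lambda_t\cdot B$ extends to an
entire $M$-valued function. Averaging with Gaussians shows that the
analytic elements are $*$-strongly dense in $M$.

\begin{prop}
  For analytic $A,B\in M$, arbitrary $B'\in M$ and $g\in\cS$,
  \begin{equation}\label{eq:CROSS}
    \langle A\Omega,\beta_g(B'B^*)A\Omega\rangle
    =\langle AJA(-i\pi)\Omega,\ U_\sigma(g)\,B'JB(i\pi)\Omega\rangle .
  \end{equation}
\end{prop}

\begin{proof}
  Let $g=x\Lambda_t$, so that $jgj=(-x)\Lambda_t$. For real $s$,
  \[
    e^{isK_\rho}(g\cdot B)\Omega=U_\rho(a_sx)B(t+s)\Omega .
  \]
  For $0\le\operatorname{Im}s\le\pi$ the imaginary part of $a_sx$ lies in
  the closed forward cone. By positivity of the energy the right side
  continues analytically to this strip. At $s=i\pi$ we obtain
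  $e^{-\pi K_\rho}(g\cdot B)\Omega=U_\rho(jgj)B(i\pi)\Omega$. With
  \eqref{eq:SEMI} this gives
  \[
    U_\sigma(g)B'JB(i\pi)\Omega=(g\cdot B')\,Je^{-\pi K_\rho}(g\cdot B)\Omega .
  \]
  Next, $AJA(-i\pi)\Omega=JA(-i\pi)J\,A\Omega$, and $JA(-i\pi)J\in M'$.
  Continuing the identity $A(s)^*e^{isK_\rho}=e^{isK}A^*$ gives
  $A(-i\pi)^*e^{-\pi K_\rho}\subset e^{-\pi K}A^*$. The right side of
  \eqref{eq:CROSS} is therefore
  \[
    \langle A\Omega,(g\cdot B')J\Delta^{1/2}A^*(g\cdot B)\Omega\rangle
    =\langle A\Omega,(g\cdot B')(g\cdot B)^*A\Omega\rangle .\qedhere
  \]
\end{proof}

\begin{prop}
  If $U_\sigma$ has a nonzero translation invariant vector, then $\rho$
  has finite statistics.
\end{prop}

\begin{proof}
  Let $\Xi$ be an invariant unit vector and $\varphi$ its state on $M$. By
  \eqref{eq:SEMI}, $\varphi\circ\beta_x=\varphi$ for the translations
  $x\in\cS$. The algebras $\beta_{ce_1}(M)$ decrease, and each local
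  $\rho(A)$ commutes with them for large $c$. So their intersection is
  $\comps1$, and by (F1)
  \begin{equation}\label{eq:LIMIT}
    \psi\circ\beta_{ce_1}\longrightarrow\varphi\qquad(c\to\infty)
  \end{equation}
  for every normal state $\psi$ on $M$. In particular $\varphi$ does not
  depend on $\Xi$. Taking $\psi=\omega$ shows that
  $\varphi\circ\rho=\omega$ on $M$.

  The support $p$ of $\varphi$ satisfies $p\le\beta_x(p)$ for
  $x=s(e_1\pm e_0)$, $s\ge0$. Both lightlike translation groups have
  semibounded generators, so a subspace invariant under half of such a
  group is invariant under all of it. Hence $\beta_{ce_1}(p)=p$, and
  $p=1$. Thus every invariant $\Xi\neq0$ is separating for $M$. For $g$
  near the identity,
  \[
    U_\sigma(g)=z(g)\,Jz(jgj)J\,U(g),\qquad z(g),\,z(jgj)\in M,
  \]
  so that $JU_\sigma(g)J=U_\sigma(jgj)$. Hence $J\Xi$ is invariant too,
  and $\Xi$ is also cyclic for $M$.

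  Fix an analytic $A\ne0$, put $g=ce_1$ in \eqref{eq:CROSS}, and take the
  mean over $c>0$. By \eqref{eq:LIMIT}, (F2) and the mean ergodic theorem,
  \[
    \|A\Omega\|^2\varphi(B'B^*)=\langle\Xi_1,B'JB(i\pi)\Omega\rangle ,
  \]
  where $\Xi_1$ is the translation invariant part of $AJA(-i\pi)\Omega$.
  It is nonzero because $\varphi$ is faithful, so we may take
  $\Xi=\Xi_1/\|\Xi_1\|$. The left side is then
  $\|A\Omega\|^2\langle B'^*\Xi,B^*\Xi\rangle$. As $\Xi$ is cyclic, there
  is a constant $\delta>0$ with
  \[
    Je^{-\pi K_\rho}B\Omega=\delta\,B^*\Xi\qquad\text{for all analytic }B .
  \]
  These vectors $B\Omega$ form a core for the relative Tomita operator
  $B\Omega\mapsto B^*\Xi$. They also form a core for $e^{-\pi K_\rho}$,
  being dense and invariant under $e^{itK_\rho}$. In terms of Connes'
  spatial derivative, with $\omega'$ the vacuum state on $M'$, we conclude
  that
  \begin{equation}\label{eq:SPATIAL}
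    d\varphi/d\omega'=\delta^{-2}e^{-2\pi K_\rho}.
  \end{equation}
  The modular group of $\varphi$ is therefore $\beta_{\Lambda_{-2\pi t}}$,
  which preserves $\rho(M)$. By Takesaki's theorem $\varphi=\chi\circ E$,
  where $E\colon M\to\rho(M)$ is a normal conditional expectation and
  $\chi=\omega\circ\rho^{-1}$.

  Let $r$ be a rotation by $\pi$ about a line in the edge of $W$. Then
  $\beta_r$ carries $\rho(M)$ to $M'$, $\chi$ to $\omega'$, and $K_\rho$
  to $-K_\rho$. So $\varphi'=\varphi\circ\beta_r$ is a state on
  $\rho(M)'$ with $d\varphi'/d\chi=\delta^{-2}e^{2\pi K_\rho}$. Comparison
  with \eqref{eq:SPATIAL} gives
  \[
    d(\chi\circ E)/d\omega'=d\chi/d(\delta^4\varphi').
  \]
  The dual operator valued weight $E^{-1}\colon\rho(M)'\to M'$ is
  characterized by
  $d(\chi\circ E)/d\omega'=d\chi/d(\omega'\circ E^{-1})$, and the index of
  $E$ is $E^{-1}(1)$ \cite{Kosaki}. Hence $E$ has index $\delta^4$.

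  By composition there is an expectation of index $\delta^{4n}$ onto
  $\rho^n(M)$, so $\dim(\rho^n(M)'\cap M)\le\delta^{4n}$. This relative
  commutant contains $\varepsilon_n(\gS_n)$. Infinite statistics would
  give $n!\le\delta^{4n}$ for all $n$, which is false.
\end{proof}

It remains to compare $T$ with $U_\sigma$. Let $\Gamma_0\subset\Gamma$ be
the group of rotations about the $x_3$-axis. Let $\mu$ be the law of
$ka_1k'$, with $k,k'$ independent and uniform in $\Gamma_0$. This is a
symmetric probability measure on $\Gamma$, so
$T(\mu)=\int T(\gamma)\,d\mu(\gamma)$ is self-adjoint.

\begin{prop}
  If $U_\sigma$ has no nonzero translation invariant vector, then
  $\|T(\mu)\|<1$.
\end{prop}

\begin{proof}
  Fix $V\in\cA(O)$ with $\|V\|\le1$. The constants $C_1,C_2,\dots$ below
  depend neither on $V$, nor on $n\ge1$, nor on $\gamma\in\Gamma$.

  \emph{Step 1: decay of $U_\sigma$.} By (F2), the joint spectral measure
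  of the translations along $e_0,e_1,e_2$ gives no weight to the origin.
  The stabilizers in $\Gamma$ of the other points of $\reals^3$ are
  abelian. By Mackey's theory, $U_\sigma|_\Gamma$ is a direct integral of
  representations induced from abelian subgroups, so it is weakly
  contained in the regular representation. Let $\phi_0$ be
  Harish-Chandra's spherical function. By \cite{CHH},
  $|\langle\eta',U_\sigma(\gamma)\eta\rangle|\le\phi_0(\gamma)\|\eta'\|\|\eta\|$
  for eigenvectors $\eta,\eta'$ of $\Gamma_0$. Summing Fourier series, we
  get
  \begin{equation}\label{eq:DECAY}
    |\langle\eta',U_\sigma(\gamma)\eta\rangle|
    \le C_1\phi_0(\gamma)\,\|\eta'\|_1\|\eta\|_1 ,
  \end{equation}
  where $\|\eta\|_1=\|\eta\|+\|R\eta\|$ and $R$ generates
  $U_\sigma|_{\Gamma_0}$. Since $\phi_0$ is spherical,
  $\int\phi_0\,d\mu^{*l}=\theta^l$, with $\theta=\phi_0(a_1)<1$.

  \emph{Step 2: local smoothing.} We use the repeated convolutions that
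  produce Ehrenpreis cutoff functions. Fix a $\Gamma_0$-invariant norm on
  the Lie algebra of $G$, and let $\partial_X$ be the generator of
  $B\mapsto\exp(sX)\cdot B$. Choose a small $\ell>0$ such that
  $gO\subset O_1$ whenever $g=\exp X_1\cdots\exp X_n$ and
  $\sum|X_i|\le\ell$. Take an even smooth probability density supported
  in $|X|\le\ell$, and let $f_n(g)\,dg$ be its image under
  $X\mapsto\exp(X/n)$. Put
  \[
    \Phi_n(B)=\int f_n(g)\,g\cdot B\,dg,\qquad V_n=\Phi_n^n(V).
  \]
  Then $V_n\in\cA(O_1)$ and $\|V_n\|\le1$. By evenness,
  $U_\rho(f_n)\xi=\xi+O(n^{-2})$ for smooth vectors $\xi$. So
  $U_\rho(f_n)^n\to1$ strongly, and
  \begin{equation}\label{eq:CONV}
    V_n\Omega=U_\rho(f_n)^nV\Omega\longrightarrow V\Omega .
  \end{equation}
  The operators $\Phi_n(B)$ are smooth in norm. Let $Xf_n$ denote the
  derivative of $f_n$ under left translation by $\exp(sX)$. Then
  \[
    \partial_X^i\Phi_n^i(B)=\int(Xf_n)(g)\;
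    g\cdot\partial_{\Ad(g^{-1})X}^{\,i-1}\Phi_n^{i-1}(B)\,dg .
  \]
  Here $\|Xf_n\|_{L^1}\le C_2n|X|$, and $\|\Ad(g^{-1})\|\le e^{C_2/n}$ on
  the support of $f_n$. Induction on $i\le n$ shows that every
  $Y=k\cdot V_n$, $k\in\Gamma_0$, satisfies
  \begin{equation}\label{eq:EHREN}
    \|\partial_X^iY\|\le(C_3n|X|)^i,\qquad 0\le i\le n .
  \end{equation}
  Note that these $Y$ also lie in $\cA(O_1)\subset M$.

  \emph{Step 3: analytic approximation.} For $\kappa\ge1$ let
  \[
    h(t)=c\,\kappa\Bigl(\frac{\sin\kappa t}{\kappa t}\Bigr)^4e^{-t^2},
    \qquad\int h(t)\,dt=1 .
  \]
  The number $c$ is bounded uniformly in $\kappa$, and
  \[
    \int|t|h(t)\,dt\le\frac{C_4}{\kappa},\quad
    \int e^{|t|}h(t)\,dt\le C_4,\quad
    \int e^{|t|}|h(t\pm i\pi)|\,dt\le C_4\kappa e^{4\pi\kappa}.
  \]
  Put $S(B)=\int h(t)\,\Lambda_t\cdot B\,dt$, and let $\partial$ generate
  $B\mapsto\Lambda_t\cdot B$. Then $S$ commutes with $\partial$, and
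  $\|(1-S)B\|\le C_4\kappa^{-1}\|\partial B\|$. Choose $\kappa=C_5n$ with
  $C_5$ large. By \eqref{eq:EHREN}, the operator
  \[
    \tilde Y=Y-(1-S)^nY=S\sum_{i<n}(1-S)^iY
  \]
  satisfies $\|\tilde Y-Y\|\le e^{-n}$. It is analytic, because the first
  factor $S$ has an entire kernel.

  For $w=0,\pm i\pi$ we have
  $\tilde Y(w)=\int\Lambda_t\cdot Y\,d\nu_w(t)$, where
  $\int e^{|t|}d|\nu_w|\le e^{C_6n}$. The integrand is norm continuous and
  local in $W$. So $\tilde Y(w)\in\gA$ and
  $\bar\rho(\tilde Y(w))=\tilde Y(w)$. Since
  $\|\Ad\Lambda_t\|=O(e^{|t|})$, the case $i=1$ of \eqref{eq:EHREN} gives
  \[
    \|\tilde Y(w)\|\le e^{C_7n},\qquad
    \|\partial_X\tilde Y(w)\|\le e^{C_7n}|X| .
  \]
  By \eqref{eq:SIGMA}, for $k\in\Gamma_0$,
  \[
    U_\sigma(k)\tilde YJ\tilde Y(w)\Omega
    =\bar\rho(k\cdot\tilde Y)\,J\bigl((jkj)\cdot\tilde Y(w)\bigr)\Omega .
  \]
  Differentiating in $k$, we obtain
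  \begin{equation}\label{eq:SOB}
    \|\tilde YJ\tilde Y(\pm i\pi)\Omega\|_1\le e^{C_8n}.
  \end{equation}

  \emph{Step 4: comparison.} Write $\gamma=ka_tk'$ with $k,k'\in\Gamma_0$
  and $t\ge0$. Put $Y=k'\cdot V_n$ and $Z=k^{-1}\cdot V_n$. Then
  \[
    \|(\gamma\cdot V_n)^*V_n\Omega\|=\|(a_t\cdot Y)^*Z\Omega\|
    \le3e^{-n}+\|(a_t\cdot\tilde Y)^*\tilde Z\Omega\| .
  \]
  By \eqref{eq:COMPRESS}, the square of the last term is the left side of
  \eqref{eq:CROSS} with $A=\tilde Z$, $B=B'=\tilde Y$ and $g=a_t$. Now
  \eqref{eq:DECAY} and \eqref{eq:SOB} yield
  \begin{equation}\label{eq:LOCAL}
    \|(\gamma\cdot V_n)^*V_n\Omega\|\le3e^{-n}+e^{C_9n}\phi_0(\gamma)^{1/2}.
  \end{equation}

  This estimate no longer refers to the wedge, and $V_n\in N$. Put
  $\zeta_n=V_nJ_NV_n\Omega$ and $b=V_n^*(\gamma\cdot V_n)$. Then
  \[
    |\langle\zeta_n,T(\gamma)\zeta_n\rangle|
    =|\langle b^*\Omega,J_Nb\,\Omega\rangle|\le\|b^*\Omega\| ,
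  \]
  and $\|b^*\Omega\|$ is the left side of \eqref{eq:LOCAL}. Integrating
  against $\mu^{*2l}$ and using Jensen's inequality gives
  \[
    \|T(\mu)^l\zeta_n\|^2\le3e^{-n}+e^{C_9n}\theta^l .
  \]
  Fix an integer $d\ge1$ with $e^{C_9}\theta^d\le e^{-1}$, and take
  $l=dn$. Let $F$ be the spectral projection of $T(\mu)^2$ for the
  interval $[e^{-1/(2d)},1]$. Then $e^{-n/2}\|F\zeta_n\|^2\le4e^{-n}$, so
  $F\zeta_n\to0$.

  By \eqref{eq:CONV}, and since $\Omega$ is separating for $N$, we have
  $V_n\to V$ strongly and $\zeta_n\to VJ_NV\Omega$. Hence
  $FVJ_NV\Omega=0$. The projection $F$ does not depend on $V$. By
  polarization it annihilates $VJ_NV'\Omega$ for all $V,V'\in\cA(O)$, and
  in particular the dense set $\cA(O)\Omega$. Thus $F=0$.
\end{proof}

\begin{proof}[Proof of the Theorems]
  Clearly (ii) implies (iii). Assume (iii). Proposition~2 and dominated
  convergence give $\|T(\mu)\|=1$. By Proposition~5, $U_\sigma$ has a
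  translation invariant vector, and by Proposition~4, $\rho$ has finite
  statistics. So (iii) implies (i). Together with Proposition~1, this
  proves Theorem~1.

  Finally, assume (i). Property~B follows from (A1) and (A2)
  \cite{Borchers}, so \cite{DR} applies to the covariant sectors with
  finite statistics. It provides a covariant field net $\cF$ with
  positive energy and a compact gauge group $\mathcal G$, such that
  $\cA(O_2)=\cF(O_2)^{\mathcal G}$ for every double cone $O_2$. Its vacuum
  is unique and cyclic for the local field algebras. The sector $\rho$
  occurs on a subspace on which the commutant $\mathcal G'$ acts
  irreducibly. It is therefore enough to show that
  $\cA(\cD)=\mathcal G'$ in this representation.

  We first show that $\cF(\cD)$ is irreducible. Let $B\in\cF(\cD)'$, let
  $A$ be a local field operator, and let
  $\chi\in C_c^\infty(\reals\setminus\{0\})$. There is a $t_0$ such that
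  the translates of $A$ by $te_0+ce_3$ commute with $B$ for $t>t_0$ and
  all $c$. Smearing in $c$, we see that
  \[
    \langle B^*\Omega,e^{itP_0}\chi(P_3)A\Omega\rangle
    -\langle A^*\Omega,e^{-itP_0}\chi(-P_3)B\Omega\rangle
  \]
  vanishes for $t>t_0$. Its Fourier transform in $t$ is then the boundary
  value of an analytic function. It vanishes near zero, because
  $P_0\ge|P_3|$, and hence identically. The two terms have frequencies of
  opposite signs, so each is zero. Thus $P_3B^*\Omega=0$. By (F2),
  $B^*\Omega$ is a multiple of $\Omega$, and so $B$ is a scalar.

  For $O_2\subset\cD$, let $\mathcal X(O_2)$ be the weakly closed span of
  $\cA(\cD)\cF(O_2)$. The algebra $\cF(O_2)$ is the closed span of the
  products of its observables with its charged multiplets of isometries.
  If $O_3\subset O_2$, each such multiplet is the product of a unitary in
  $\cA(O_2)$ with a multiplet in $\cF(O_3)$. So
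  $\mathcal X(O_2)=\mathcal X(O_3)$. Since $\cD$ is connected,
  $\mathcal X(O_2)$ does not depend on $O_2$. It contains $1$ and is
  stable under right multiplication by every local field algebra in
  $\cD$, so it equals $\cF(\cD)$. Averaging over $\mathcal G$ gives
  $\cA(\cD)=\cF(\cD)^{\mathcal G}=\mathcal G'$. Thus (i) implies (ii).
\end{proof}

\end{document}
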